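\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\T{\mathbb T}
\def\X{\mathcal X}\def\Y{\mathcal Y}\def\G{\mathcal G}\def\D{\mathcal D}
\def\Mod{\mathcal M_{sec\ge0}}
\def\eps{\varepsilon}\def\st{{\rm st}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Nonconnected Moduli Spaces\\ of Nonnegatively Curved Metrics on $S^2\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the moduli space of nonnegatively curved metrics on $S^2\times S^3$ has infinitely many connected components, and that the same holds for the nontrivial $S^3$-bundle over $S^2$. No closed simply connected manifold of dimension less than seven was known to have a disconnected moduli space of such metrics. The proof uses no index theory. It rests on a rigidity theorem: certain circle fibrations over products of two-dimensional orbifolds persist, as Riemannian submersions, under every deformation through metrics of nonnegative sectional curvature.
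\end{abstract}

\section{Introduction}

Given two metrics of nonnegative sectional curvature on a closed manifold $M$, can one be deformed into an isometric copy of the other without creating negative curvature? This is the question of the components of the moduli space $\Mod(M)$. For $S^2$ and $S^3$ the Ricci flow shows that there is only one. We begin with what is known in higher dimensions.

Kreck and Stolz ([KS]) defined an invariant of positive scalar curvature metrics on certain spin manifolds of dimension $4n+3$. Kapovitch, Petrunin and Tuschmann ([KPT]) noted that it distinguishes infinitely many nonnegatively curved metrics on some simply connected $7$-manifolds. Dessai, Klaus and Tuschmann ([DKT]) obtained infinitely many path components in every dimension $4n+3\ge7$, using circle bundles over $\C P^{2n}\times\C P^1$. Dessai ([De1]) and Goodman ([Go]) added further $7$-manifolds, among them the Milnor spheres.

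The published results in other dimensions use the fundamental group. Tuschmann and Wiemeler ([TW]) take products with tori. Relative $\eta$-invariants were applied by Dessai and Gonz\'alez-\'Alvaro ([DG]) to homotopy $\R P^5$'s, by Goodman and Wermelinger ([GW]) to quotients of $S^2\times S^3$ by involutions, and by Dessai ([De2]) in dimensions $4n+1\ge9$. None of these tools applies to a simply connected $5$-manifold, and the question remained open for $S^2\times S^3$ itself. Our main result answers it.

\begin{theorem}\label{main}
Let $M$ be $S^2\times S^3$ or the nontrivial $S^3$-bundle over $S^2$. Then $\Mod(M)$ has infinitely many connected components. Infinitely many of them consist entirely of metrics which have a totally geodesic immersed flat plane through every point.
\end{theorem}

Positively curved metrics on $S^2\times S^3$ are constructed in recent preprints of Guo, Fang and Lu ([GFL]) and of Ottenburger ([Ot]), by deforming nonnegatively curved metrics. Theorem \ref{main} shows that the starting point matters. From infinitely many components one cannot reach a metric which is positively curved at even one point.

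As in [DKT], our metrics live on circle bundles over products, but the factors are now orbifolds. Let $B_1$ and $B_2$ be the quotients of $S^3\subset\C^2$ by the circle actions with weights $(3,4)$ and $(5,7)$. For integers
\begin{equation}\label{kl}
k>7,\qquad l>12,\qquad \gcd(35k,12l)=1,
\end{equation}
let $M_{k,l}$ be the quotient of $S^3\times S^3$ by the free circle action with weights $(3l,4l,-5k,-7k)$. It fibres in circles over $B=B_1\times B_2$. Roughly speaking, a metric on $M_{k,l}$ is \emph{split} if this fibration is a Riemannian submersion, and the metric on $B$ is a product up to a Cheeger-type twist ([Ch]) by the rotations of the factors. The precise notion is given in Definition \ref{split}. Theorem \ref{main} follows from the next result, in which no symmetry is assumed.

\begin{theorem}\label{rigid}
The classes of split metrics form a nonempty open and closed subset of $\Mod(M_{k,l})$. A given Riemannian manifold is isometric to a nonnegatively curved split metric on $M_{k,l}$ for at most finitely many pairs $(k,l)$.
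\end{theorem}

A result of Belegradek, Kwasik and Schultz then gives open simply connected examples of dimension six.

\begin{corollary}\label{cor}
For $M$ as in Theorem \ref{main}, the moduli space of complete nonnegatively curved metrics on $M\times\R$ has infinitely many connected components.
\end{corollary}

The idea of averaging the variation of curvature over the mixed planes of a product is due to Berger ([Be]). Bourguignon, Deschamps and Sentenac ([BDS]) studied higher variations and found the role of Killing fields. For related infinitesimal results on circle bundles see [SS]. Our second-order inequality is akin to Yano's formula ([Ya]). We turn these infinitesimal arguments into a description of all nearby metrics by an iteration of Nash--Moser type ([Mo]), and then prove that the structure cannot degenerate along a deformation. The cone points are needed: they exclude the nonabelian Cheeger deformations with which the construction in [Ot] begins. We leave open whether our metrics can be joined through positive Ricci curvature.

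Section \ref{prelim} describes the manifolds and contains the curvature formulas and linear estimates. The theorems and the corollary are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Spaces and moduli spaces of metrics}

Spaces of complete metrics carry the topology of smooth convergence on compact sets, which is metrizable. The space $\Mod(M)$ is the quotient of the space of nonnegatively curved metrics by the full diffeomorphism group. Hence an invariant set of such metrics which is open and sequentially closed projects to a union of connected components.

We write $\|\cdot\|_j$ for $C^j$ norms. The constants $C$ may change from line to line. Calculations on orbifolds take place in orbifold charts.

\subsection{Circle bundles over products of spindles}

Let $p,q\ge3$ be coprime. The quotient $B(p,q)$ of the round $S^3$ by the circle with weights $(p,q)$ is conformally $\C\cup\{\infty\}$, with cone points of orders $p,q$ at $0,\infty$. We denote the rotation field by $K$. The tangent line bundle $T$ has degree $1/p+1/q$, so there are no holomorphic quadratic differentials. The holomorphic sections of $T$ and $T^2$ are the constant multiples of $Z=z\partial_z$ and $Z^2$, respectively. Indeed, since $p,q\ge3$, invariance under the local groups forces them to vanish at the cone points to the same order as $Z$ and $Z^2$.

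Put $B_1=B(3,4)$ and $B_2=B(5,7)$, with rotation fields $K_1,K_2$, and let $M=M_{k,l}$. Then $B=(S^3\times S^3)/T^2$, and $M$ is the quotient by the kernel of the character $z_1^kz_2^l$. The remaining circle acts on $M$ with quotient $B$. Its generator $V$ has period $2\pi$ and no zeros. Let $\pi_i:M\to B_i$ be the projections. The torus $T^3=T^4/S^1$ acts on $M$. It is generated by $V$ and $2\pi$-periodic lifts $\hat K_i$ of $K_i$, where $\hat K_i$ acts on the $i$-th sphere only.

The metrics induced by the round metrics are called \emph{standard}. The standard metric of $M$ has $\sec\ge0$. Its connection form $\eta_\st$ has curvature $\Omega_1+\Omega_2$, where $\Omega_i$ is a form on $B_i$ and
\begin{equation}\label{flux}
\Big|\int_{B_1}\Omega_1\Big|=\frac{2\pi k}{12},\qquad \Big|\int_{B_2}\Omega_2\Big|=\frac{2\pi l}{35}.
\end{equation}
So the inequalities in (\ref{kl}) say that on each factor the circle bundle has larger degree than the tangent bundle.

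\begin{proposition}\label{top}
$M_{k,l}$ is diffeomorphic to $S^2\times S^3$ if $l$ is even, and to the nontrivial $S^3$-bundle over $S^2$ if $l$ is odd.
\end{proposition}

\begin{proof}
As a free circle quotient of $S^3\times S^3$, it is simply connected with $H_2=\Z$. Its tangent bundle is stably the sum of the line bundles given by the four weights. Hence $w_2$ is $7l-12k$ times the generator. Now apply Barden's classification [Ba].
\end{proof}

Let $E\subset T^*M$ be the annihilator of $V$. Then $E=E_1\oplus E_2$ with $E_i=\pi_i^*T^*B_i$. We write points of $E$, and of $T^*B$, as $(\alpha,\beta)$, and regard symmetric tensors as polynomials in $(\alpha,\beta)$. We put
$$a=\alpha(K_1),\qquad b=\beta(K_2).$$
A metric $g$ on $M$ is equivalent to the triple $(\gamma,\eta,f)$, where $f=|V|$, $\eta=f^{-2}g(V,\cdot)$, and
$$\gamma=\gamma_{11}+2\gamma_{12}+\gamma_{22}=|\alpha|^2+2\langle\alpha,\beta\rangle+|\beta|^2$$
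is the restriction of the dual metric to $E$. Thus $g=\gamma^{-1}+f^2\eta^2$. If $\gamma$ is $V$-invariant, it is the dual of a metric on $B$ for which $M\to B$ is a Riemannian submersion. If $\eta$ is $V$-invariant, it is a connection.

\begin{definition}\label{split}
We call $\gamma$ \emph{split} if $\gamma=\gamma_1+2c\,ab+\gamma_2$, where $\gamma_i$ is the dual of a metric on $B_i$ in the standard conformal class, $c$ is a constant, and $c\,L_{K_i}\gamma_i=0$ for $i=1,2$. We call $g$ \emph{split} if $\gamma$ is split and $\eta$ is a connection.
\end{definition}

There is no condition on $f$. The standard metric is split.

\subsection{The curvature of mixed planes}

Let $X,Y$ be the vectors dual to $\alpha,\beta$. We consider the functions
$$R=g(R(X,Y)Y,X),\qquad \omega=d\eta(X,Y)$$
on $E$. For a dual metric $\gamma$ on $B$, the function $R_B(\gamma)$ is defined like $R$.

\begin{lemma}\label{oneill}
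We have
$$R=\hat R(\gamma,\eta)-\tfrac34f^2\omega^2+\tfrac14f^{-2}\big((V\gamma_{12})^2-V\gamma_{11}\,V\gamma_{22}\big),$$
where the differential expression $\hat R$ does not involve $f$ and commutes with the circle action. If $\gamma$ is $V$-invariant, then $\hat R(\gamma,\eta)=R_B(\gamma)$ for every $\eta$.
\end{lemma}

\begin{proof}
Extend $\alpha,\beta$ with constant coefficients in coordinates $x$ on $B_1$ and $y$ on $B_2$. These forms are closed, so
\begin{equation}\label{closed}
\nabla_X\alpha=\tfrac12d\gamma_{11},\qquad \nabla_Y\beta=\tfrac12d\gamma_{22},\qquad \nabla_X\beta+\nabla_Y\alpha=d\gamma_{12}.
\end{equation}
Also $\nabla_X\beta-\nabla_Y\alpha=[X,Y]^\flat$. Inserting this into the definition of $R$ gives the formula of [MMM],
\begin{align*}
R={}&\tfrac12XX\gamma_{22}+\tfrac12YY\gamma_{11}-\tfrac12(XY+YX)\gamma_{12}\\
&+\tfrac14\big(|d\gamma_{12}|^2-\langle d\gamma_{11},d\gamma_{22}\rangle\big)-\tfrac34|[X,Y]|^2.
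\end{align*}
Now decompose each differential orthogonally along $E\oplus\R\eta$, and $[X,Y]$ along $\ker\eta\oplus\R V$. If $\gamma$ is invariant, the terms without $f$ give the same formula on $B$.
\end{proof}

Next let $\gamma=\gamma_1+2h+\gamma_2$ on $B$, where $\gamma_i$ is any dual metric on $B_i$ and $h$ is bilinear in $\alpha,\beta$. For a function $u$ on $T^*B_1\times T^*B_2$, let
$$H^1_u=\partial_\alpha u\cdot\partial_x-\partial_xu\cdot\partial_\alpha,\qquad H^2_u=\partial_\beta u\cdot\partial_y-\partial_yu\cdot\partial_\beta$$
be its partial Hamiltonian fields. Then $\G_i=H^i_{\gamma_i/2}$ is the geodesic field of $B_i$. The fields
$$\X=\G_1+H^2_h,\qquad \Y=\G_2+H^1_h$$
project to $X$ and $Y$, and their sum is the geodesic field of $\gamma$. Put
$$P_i=\G_ih,\qquad Q=(\partial_1\partial_2h)(H^1_h,H^2_h),$$
where $\partial_1\partial_2h$ is the mixed second derivative on $T^*B_1\times T^*B_2$. The projection of $[\X,\Y]$ to $TB_1\oplus TB_2$ is
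$$\delta=\delta_0+\big(H^2_h\partial_\alpha h,\,-H^1_h\partial_\beta h\big),\qquad \delta_0=(\partial_\alpha P_1,-\partial_\beta P_2).$$
Let $\mu$ be $e^{-(\gamma_1+\gamma_2)/2}$ times the Liouville measure. We also write $\mu$ for its $V$-invariant lift to $E$.

\begin{lemma}\label{base}
We have $R_B=-\G_1\G_2h-H^1_hP_1-H^2_hP_2-Q-\frac34|\delta|^2$, and
$$\int R_B\,d\mu=\int\big(P_1^2+P_2^2-Q-\tfrac34|\delta|^2\big)\,d\mu .$$
\end{lemma}

\begin{proof}
Regard $\alpha,\beta$ as tautological sections over $T^*B$. From (\ref{closed}) and the absence of torsion we get
\begin{equation}\label{parallel}
\nabla_\X\alpha=\nabla_\Y\beta=0,\qquad \nabla_\X\beta=-\nabla_\Y\alpha=\tfrac12\delta^\flat .
\end{equation}
Let $W$ be a tangent vector of $T^*B$, with projection $w\in TB$ and component $W^{(2)}$ along $T^*B_2$. The covariant derivative of a closed form is symmetric, so $\langle\nabla_W\beta,\alpha\rangle=\frac12\langle\delta,w\rangle+W^{(2)}h$. Moreover $\langle\nabla_\X\beta,\alpha\rangle=\X h=P_1$. Therefore
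$$R_B=-\langle\nabla_\Y\nabla_\X\beta+\nabla_{[\X,\Y]}\beta,\alpha\rangle=-\Y P_1-\tfrac34|\delta|^2-[\X,\Y]^{(2)}h .$$
Differentiating $H^2_hh=0$ along $\G_2$ and $H^1_h$ gives $[\X,\Y]^{(2)}h=H^2_hP_2+Q$. This proves the first formula. Partial Hamiltonian fields preserve the Liouville measure, so
\begin{equation}\label{parts}
\int\G_iu\,d\mu=0,\qquad \int H^i_hu\,d\mu=-\int P_iu\,d\mu .
\end{equation}
This gives the second formula.
\end{proof}

\begin{lemma}\label{second}
Let $h=c\,ab+e$, and assume that $\gamma_1+2c\,ab+\gamma_2$ is positive definite.
\begin{enumerate}
\item[(a)] Put $\rho=\|e\|_2$ if $e$ is invariant under both rotations, and $\rho=|c|+\|e\|_2$ otherwise. Then $\|\delta-\delta_0\|_0\le C\rho\|e\|_2$ and
$$\Big|\int Q\,d\mu\Big|\le C\rho\|e\|_2^2+C\|e\|_0\|\G_1(c\,ab)\|_0\|\G_2(c\,ab)\|_0 .$$
If $e=0$, then $Q=0$.
\item[(b)] If $P_1$ is trace-free in $\alpha$ and $P_2$ is trace-free in $\beta$, then, in the metric dual to $\gamma_1+2c\,ab+\gamma_2$,
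$$\frac34\int|\delta_0|^2d\mu\ \ge\ \frac98\int(P_1^2+P_2^2)\,d\mu .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The expressions $\delta-\delta_0$ and $Q$ are quadratic and cubic in $h$, respectively. The fields $H_a=H^1_a$ and $H_b=H^2_b$ generate the rotations and annihilate $a$ and $b$. Hence both expressions vanish for $e=0$. The part of $H^2_h\partial_\alpha h$ linear in $e$ is $c\,a\,\partial_\alpha H_be-c\,(\partial_\alpha a)H_be$, and similarly for the other component. The part of $Q$ quadratic in $e$ is
$$c\,\big(H_ae\cdot H_be+b\,H^2_eH_ae+a\,H^1_eH_be\big).$$
These terms vanish if $e$ is invariant. The part of $Q$ linear in $e$ is $c^2ab\,H_aH_be$. Two integrations by parts turn its integral into $\int e\,\G_1(c\,ab)\,\G_2(c\,ab)\,d\mu$.

(b) At a given point choose $\gamma_i$-unit vectors $v_i$ with $K_i\in\R v_i$. Positive definiteness gives $2c\,ab\le\alpha(v_1)^2+\beta(v_2)^2$. By duality,
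$$|(w_1,w_2)|^2\ge\sum_i\big(|w_i|^2-\tfrac12\langle w_i,v_i\rangle^2\big),$$
where the right side uses the metrics of the factors. For a trace-free quadratic form $P$ on $\R^2$ and any unit vector $v$, the functions $(\partial_vP)^2$ and $P^2$ have the same Gaussian mean. So $\int|\delta_0|^2d\mu\ge\frac32\int(P_1^2+P_2^2)\,d\mu$.
\end{proof}

Given a connection $\eta$, we denote the horizontal lifts of $\X,\Y$ to $E$ by the same letters. Then (\ref{parallel}) holds on $M$ as well, with $\delta$ the projection of $[\X,\Y]$ to $TM$.

\begin{lemma}\label{first}
Let $\gamma=\gamma_1+2c\,ab+\gamma_2$.
\begin{enumerate}
\item[(a)] Suppose that $\gamma$ is split. Then $R_B=0$. If $\eta$ is a connection with $\omega=0$, then $\X,\Y$ commute on $E$ and preserve $\mu$, and $X,Y$ are parallel along them. The derivative of $\hat R(\cdot,\eta)$ at $\gamma$ in the direction $e=e_{11}+2e_{12}+e_{22}$ is
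$$Le=\tfrac12\X^2e_{22}+\tfrac12\Y^2e_{11}-\X\Y e_{12}.$$
\item[(b)] In general, the derivative $\dot R_B$ of $R_B$ at $\gamma$ in a direction $e$ satisfies $|\int\dot R_B\,d\mu|\le C(\|P_1\|_2+\|P_2\|_2)\|e\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $h=c\,ab$ we have $[\X,\Y]=H^1_{P_1}-H^2_{P_2}$ on $T^*B$. In case (a), $P_1=P_2=0$. So all claims except the formula for $L$ follow from Lemma \ref{base}, (\ref{parallel}) and (\ref{parts}). They imply $R(X,Y)X=R(X,Y)Y=0$. Modulo terms containing these two vectors, the first variation of $R$ is
$$\tfrac12\big(\nabla^2_{X,Y}\dot g(X,Y)+\nabla^2_{Y,X}\dot g(X,Y)-\nabla^2_{X,X}\dot g(Y,Y)-\nabla^2_{Y,Y}\dot g(X,X)\big),$$
see [Bes, 1.174]. This equals $Le$, because $\dot g(X,Y)=-e_{12}$, and so on. The difference $R-\hat R$ vanishes to second order.

For (b), the same calculation on $B$ gives $\dot R_B=Le$ up to terms which contain $P_1$, $P_2$ or a derivative of these as a factor. Now use (\ref{parts}).
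\end{proof}

\subsection{Twisted Killing fields on spindles}

In this subsection $B(p,q)$ carries a metric in the standard conformal class. The constants depend only on a $C^4$ bound for the logarithm of the conformal factor. For a vector field $s$ with values in a Hermitian line bundle with connection, $Ds$ denotes the symmetrized covariant derivative.

\begin{lemma}\label{killing}
Let $\Lambda\ge1$, and let $\mathcal L$ be a Hermitian line bundle with unitary connection. Assume one of the following.
\begin{enumerate}
\item[(i)] $|\deg\mathcal L|>1/p+1/q$, and the curvature has $C^1$ norm at most $\Lambda$.
\item[(ii)] The metric is rotation invariant, $\mathcal L$ is trivial with connection $d+i\lambda K^\flat$, only sections of rotation weight $n$ are considered, and $\Lambda^{-1}\le|n|+|\lambda|\le\Lambda$.
\end{enumerate}
Then sections $u$ of $\mathcal L$ and $\mathcal L$-valued vector fields $s$ satisfy
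$$\|u\|_{L^2}\le C\Lambda^{4}\|\nabla u\|_{L^2},\qquad \|s\|_0\le C\Lambda^{4}\|Ds\|_0 .$$
\end{lemma}

\begin{proof}
For a section $v$ of a line bundle with curvature $-i\Omega\vol$ we have
\begin{equation}\label{lelong}
d\,{\rm Im}\langle\nabla v,v\rangle=\big(2|\partial v|^2-2|\bar\partial v|^2-\Omega|v|^2\big)\vol .
\end{equation}
Put $w=\Omega$ in case (i) and $w=n+\lambda|K|^2$ in case (ii). Then $\|w\|_0\le C\Lambda$, $\|w\|_{L^2}\ge(C\Lambda)^{-1}$, and
$$\int w^2|u|^2\le C\Lambda\,\|\nabla u\|_{L^2}\big(\|u\|_{L^2}+\|\nabla u\|_{L^2}\big).$$
In case (i) this follows by integrating (\ref{lelong}) against $\Omega$, and in case (ii) from $\nabla_Ku=iwu$. By the Kato and Poincar\'e inequalities, $|u|$ is within $C\|\nabla u\|_{L^2}$ of a constant in $L^2$. The first estimate follows.

For the second estimate put $t=\|Ds\|_0$. Along a unit speed geodesic, the absolute value of the tangential component of $s$ is $t$-Lipschitz.

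In case (i), write $s=s_++\overline{s_-}$ with sections $s_\pm$ of $T\otimes\mathcal L^{\pm1}$, and normalize $\max(|s_+|^2+|s_-|^2)=1$. The trace-free part of $Ds$ gives $|\bar\partial s_\pm|\le Ct$. The product $s_+s_-$ is a section of the fixed bundle $T^2$. So by ellipticity $\|s_+s_--\zeta Z^2\|_0\le Ct$ for some $\zeta\in\C$.

Suppose that $\Lambda t^{1/3}$ is small. (If $t=0$, replace it by a small positive number.) One of $s_\pm$, say $v$, is a section of a bundle of degree at most $-1/pq$. Integrating $d\big({\rm Im}\langle\nabla v,v\rangle/(|v|^2+t)\big)$ gives
$$\int\frac{\Omega|v|^2}{|v|^2+t}=\int\frac{2t(|\partial v|^2-|\bar\partial v|^2)}{(|v|^2+t)^2}\ge-Ct .$$
Since $|v|\ge|\zeta||Z|^2-Ct$, the set $\{|v|<t^{1/3}\}$ has area at most $Ct^{1/3}/|\zeta|$. Hence
$$\frac{2\pi}{pq}\le Ct+C\Lambda\int\frac{t}{|v|^2+t}\le C\Lambda t^{1/3}\big(1+|\zeta|^{-1}\big).$$
So $\zeta$ is small, and $|s_+||s_-|$ is small everywhere. Then the squared tangential component of $s$ in any direction is close to $|s_+|^2+|s_-|^2$, up to a fixed normalizing factor. Following geodesics from a maximum point, we see that this sum is close to $1$ everywhere. By connectedness, one of $s_\pm$ has no zeros. This is impossible, since both bundles have nonzero degree. Thus $t\ge C^{-1}\Lambda^{-3}$.

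In case (ii), write $s=s_r\partial_r+s_KK$, where $r$ is the distance from a cone point. The field $s$ vanishes at the cone point, so $|s_r|\le Ct$. Outside two small fixed discs around the cone points, the components $Ds(K,K)$ and $Ds(\partial_r,K)$ give
$$|ws_K|\le Ct,\qquad |\partial_rs_K|\le C\Lambda t.$$
Somewhere in this annulus $|w|\ge(C\Lambda)^{-1}$. So $|s|\le C\Lambda t$ on the annulus. Every geodesic reaches the annulus in bounded time, which proves the estimate.
\end{proof}

\begin{lemma}\label{korn}
Let ${\rm pr}$ be the standard $L^2$ projection onto $\R K$. Real vector fields satisfy $\|s-{\rm pr}\,s\|_{L^2}\le C\|Ds\|_{L^2}$.
\end{lemma}

\begin{proof}
The trace-free part of $Ds$ is $\bar\partial s$. So $s$ is within $C\|Ds\|_{L^2}$ of some $c_1K+c_2JK$, where $J$ is the complex structure. Fix a nonconstant rotation invariant function $\psi$ with $(JK)\psi\ge0$. Then $\int\psi\dv s=-\int s\psi$ shows that $|c_2|\le C\|Ds\|_{L^2}$.
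\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{rigid} and Corollary \ref{cor}}\label{proofs}

We first show that a nonnegatively curved metric which is almost split becomes much more nearly split after a small diffeomorphism. Iteration then gives openness. Closedness and the finiteness statement follow from a priori bounds for the fibration.

\subsection{Improving an almost split metric}

Fix a split metric $g_0$. Gauge transformations preserve splitness and change $\eta$ by exact forms on $B$. So we may assume that its connection satisfies $d^*(\eta-\eta_\st)=0$, where $d^*$ refers to the standard metric of $B$.

For a metric $g=(\gamma,\eta,f)$ near $g_0$, let $\bar\eta$ be the average of $\eta$ over the circle. Let $\gamma^*=\gamma_1+2c\,ab+\gamma_2$ be the standard $L^2$ projection of $\gamma$ onto the tensors of this form, with $c\in\R$ and $\gamma_i$ a function on $B_i$ times the standard dual metric. This projection is given by averaging and is bounded in every $C^j$. Put
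$$\D(g)=\big(\gamma-\gamma^*,\ cL_{K_1}\gamma_1,\ cL_{K_2}\gamma_2,\ \eta-\bar\eta,\ d^*(\bar\eta-\eta_\st)\big).$$
Then $\D(g_0)=0$, and $\D(g)=0$ implies that $g$ is split. We write diffeomorphisms near the identity as $\exp\xi$, using the standard metric.

\begin{proposition}\label{step}
There are $\kappa,\nu\in(0,\frac1{100})$ and a $C^5$ neighbourhood $\mathcal U$ of $g_0$ with the following property. Let $g\in\mathcal U$ have $\sec\ge0$, and suppose that
$$\|g\|_j\le A_jN^j\ \text{ for all }j,\qquad \|\D(g)\|_0\le\eps,\qquad 1\le N\le\eps^{-\nu}.$$
If $\eps$ is small enough, there is a diffeomorphism $\phi=\exp\xi$ with
$$\|\xi\|_j\le C_jN^j\eps^{1/2}\ \text{ for all }j,\qquad \|\D(\phi^*g)\|_0\le\eps^{1+\kappa/3}.$$
The threshold for $\eps$, and each $C_j$, depend only on $g_0$ and finitely many of the $A_i$.
\end{proposition}

\begin{proof}
The condition $cL_{K_i}\gamma_i=0$ has two branches, so we distinguish two cases.
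\begin{itemize}
\item Case I: $|c|\le\eps^\kappa$. Put $\tau=\kappa$ and $\sigma=\nu$, and let $\T$ be the circle generated by $V$.
\item Case II: $|c|>\eps^\kappa$. Put $\tau=\frac12$, $\sigma=\kappa$ and $\T=T^3$.
\end{itemize}
For a tensor $S$ we write $S=O(\eps^t)$ if
$$\|S\|_j\le C_jN^j\eps^{t-m_0\sigma}\quad\text{for all }j,$$
where $m_0$ is an absolute constant which may grow from line to line. The proof has finitely many lines. So we can choose first $\kappa$ and then $\nu\le\kappa$ such that always $m_0\sigma<\tau/10$.

This notation is compatible with products and derivatives. In Case II it also absorbs fixed powers of $1/c$. The interpolation inequalities on balls of radius $1/N$ give the following rule, which we use freely: if $S=O(1)$ and $\|S\|_{L^1}\le C\eps^{t-m_0\sigma}$, then $S=O(\eps^t)$. In particular $\D(g)=O(\eps)$.

In Case I put $\gamma^0=\gamma_1+\gamma_2$. In Case II replace the $\gamma_i$ by their averages over the rotations, which changes them by $O(\eps)$, and put $\gamma^0=\gamma^*$. In both cases $\gamma^0$ is split and $\T$-invariant, and
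$$\gamma-\gamma^*=O(\eps),\qquad \G_i(c\,ab)=O(\eps),\qquad \gamma-\gamma^0=O(\eps^\tau).$$

\medskip\noindent\emph{Step 1: Linear operators.}
Call a connection \emph{adapted} if it is $\T$-invariant and has $\omega=0$ with respect to $\gamma^0$. In Case I, $\eta^*=\eta_\st$ is adapted. In Case II we define an adapted connection $\eta^*$ by declaring the vectors
$$(\gamma_1\alpha)^{\st}+c\,a\hat K_2,\qquad (\gamma_2\beta)^{\st}+c\,b\hat K_1$$
horizontal, where $(\cdot)^\st$ is the standard horizontal lift. The corresponding fields on $E$ commute, so $\omega=0$.

Let $\eta^0$ be any adapted connection which, like $\eta^*$, is bounded in $C^5$ and has $\|\eta^0\|_j\le C_jN^j$. Let $\X,\Y$ be the commuting fields of $(\gamma^0,\eta^0)$, and let $\tr_i$ be the trace with respect to $\gamma_i$. Put
$$\dv_1=\tr_1\X\ \text{ on tensors of degree one in }\alpha,\qquad \Delta_1=\dv_1\X\ \text{ in degree zero}.$$
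Define $\dv_2$ and $\Delta_2$ likewise, using $\Y$. The operators $\X,\tr_1$ commute with $\Y,\tr_2$.

Let $\chi$ be a character of $\T$, with weights $m,n_1,n_2$ for $V,\hat K_1,\hat K_2$ (only $m$ in Case I). On functions of weight $\chi$, the operator $\X$ is the horizontal lift of $\G_1$ plus, in Case II, multiplication by $ic(n_2-m\eta^0(\hat K_2))a$. For fixed $(y,\beta)$ it is therefore the symmetrized covariant derivative on $B_1$, twisted by a line bundle of degree $\pm mk/12$.

If $\chi\ne0$, Lemma \ref{killing} applies: part (i) if $m\ne0$, and part (ii) with $(n,\lambda)=(n_1,cn_2)$ if $m=0$. We can take $\Lambda=C|\chi|$ in Case I and $\Lambda=C|\chi|/|c|$ in Case II. So $\Delta_1$ has an inverse $G_1$, with $L^2$ norm at most $C\Lambda^8$. If $\chi=0$, then $\Delta_1$ is the Laplacian of $B_1$, and we let $G_1$ be its Green operator. Thus $\Delta_1G_1\dv_1=\dv_1$, and $S-G_1\Delta_1S$ is always $\T$-invariant and pulled back from $B_2$.

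We claim that $G_1$ preserves the class $O(\eps^t)$. It commutes with the uniformly elliptic operator $\mathcal A=-\Delta_1+\Y^*\Y-V^2$ on $M$. Powers of $|\chi|$ are controlled by a fixed number of derivatives. So for $S=O(\eps^t)$,
$$\|\mathcal A^jG_1S\|_{L^2}=\|G_1\mathcal A^jS\|_{L^2}\le C_jN^{2j}\eps^{t-m_0\sigma}.$$
Interior estimates on balls of radius $1/N$ prove the claim. The same holds for the analogous operator $G_2$, and for the Green operator of $\Delta_1+\Delta_2$ on functions. Two applications of the second estimate of Lemma \ref{killing}, summed over $\chi\ne0$, give the following.

\begin{itemize}
\item[(A)] If $S=O(1)$ is bilinear in $\alpha,\beta$ and $\X\Y S=O(\eps^t)$, then $S$ differs from its $\T$-average by $O(\eps^t)$.
\end{itemize}
We also need a statement about $1$-forms. Put $d^Hu=du-(Vu)\eta^0$.
\begin{itemize}
\item[(B)] Let $\vartheta=O(\eps^s)$ be a $1$-form with $\vartheta(V)=0$ and $d\vartheta(X,Y)=O(\eps^t)$. Then $\vartheta=d^Hu+\vartheta^0+O(\eps^t)$. Here $u=O(\eps^s)$ has $\T$-average zero, $\vartheta^0$ is $\T$-invariant with $d\vartheta^0(X,Y)=0$, and both depend linearly and equivariantly on $\vartheta$.
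\end{itemize}
To see this, put $\vartheta_1=\vartheta(X)$ and $\vartheta_2=\vartheta(Y)$, so that $d\vartheta(X,Y)=\X\vartheta_2-\Y\vartheta_1$. For $u=G_1\dv_1\vartheta_1$ we have $\Delta_1(\vartheta_2-\Y u)=\dv_1d\vartheta(X,Y)$. So, up to $O(\eps^t)$, the tensor $\vartheta_2-\Y u$ is invariant and pulled back from $B_2$. Then $\Y(\vartheta_1-\X u)=O(\eps^t)$. So, up to $O(\eps^t)$, the tensor $\vartheta_1-\X u$ is invariant and pulled back from $B_1$. These two pullbacks, together with the differential of the average of $u$, define $\vartheta^0$.

\medskip\noindent\emph{Step 2: An adapted connection near $\eta$.}
By Lemmas \ref{base} and \ref{second}(a),
\begin{equation}\label{rankone}
R_B(\gamma^*)=-\G_1\G_2(c\,ab)+O(\eps^{1+\tau}),
\end{equation}
where all terms vanish in Case II. Hence $\hat R(\gamma,\eta)=O(\eps)$. Since $R\ge0$, Lemma \ref{oneill} gives $\omega=O(\eps^{1/2})$.

We can therefore apply (B), for the connection $\eta^*$, to $\vartheta=\bar\eta-\eta^*$ with $s=0$ and $t=\tau$. The resulting $u$ is a function on $B$. The non-invariant part of $d^*(\bar\eta-\eta_\st)=O(\eps)$ shows that $d^*du=O(\eps^\tau)$, so $u=O(\eps^\tau)$. Thus $\eta^0=\eta^*+\vartheta^0$ is adapted and $\eta-\eta^0=O(\eps^\tau)$. From now on the operators of Step 1 refer to this $\eta^0$.

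\medskip\noindent\emph{Step 3: The first variation.}
Put $e=\gamma-\gamma^0$. Expand $\hat R(\cdot,\eta)$ at $\gamma^*$. Its derivative there differs from $L$ by $O(\eps^\tau)$. With (\ref{rankone}) we obtain
$$\hat R(\gamma,\eta)=Le+O(\eps^{1+\tau}).$$
By Lemma \ref{oneill}, $\hat R\ge-O(\eps^2)$. On the other hand $\int Le\,d\mu=0$ by Lemma \ref{first}(a). So $Le$ is small in $L^1$, and interpolation gives
\begin{equation}\label{Le}
Le=O(\eps^{1+\tau}).
\end{equation}

Let $\xi=\xi_1(\alpha)+\xi_2(\beta)=O(\eps)$, viewed as a vector field in $\ker\eta^0$. Along $E$, the geodesic field of $g$ does not depend on $f$, and it equals $\X+\Y+O(\eps^\tau)$. So pulling back by $\exp\xi$ changes $e$, up to $O(\eps^{1+\tau})$, into $e-2(\X+\Y)\xi$. This tensor has the components
$$e_{11}-2\X\xi_1,\qquad e_{12}-\X\xi_2-\Y\xi_1,\qquad e_{22}-2\Y\xi_2,$$
and the same image under $L$ as $e$.

We make two such changes. The tensors $e_{11}$, $e_{22}$ and $\dv_ie_{12}$ are $O(\eps)$, so both vector fields below are $O(\eps)$. First take
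$$\xi_2=G_1\dv_1e_{12},\qquad \xi_1=G_2\dv_2(e_{12}-\X\xi_2).$$
This achieves $\dv_1e_{12}=\dv_2e_{12}=0$. Then put $t_i=\tr_ie_{ii}$ and take $\xi=\X u-\Y u$, where $2(\Delta_1+\Delta_2)u=t_1-t_2$ up to a constant. This leaves $e_{12}$ unchanged and makes $t_1-t_2$ constant. Now
$$2\tr_1Le=\Delta_1e_{22}+\Y^2t_1,\qquad 2\tr_2\tr_1Le=(\Delta_1+\Delta_2)t_1 .$$
By (\ref{Le}), $t_1$ is constant up to $O(\eps^{1+\tau})$, and hence $\Delta_1e_{22}=O(\eps^{1+\tau})$. Likewise $\Delta_2e_{11}=O(\eps^{1+\tau})$. So, up to this error, $e_{ii}$ is invariant and pulled back from $B_i$. Then (\ref{Le}) and (A) show that $e_{12}$ is invariant up to the same error.

Denote the pulled back metric again by $g$. It still satisfies $\eta-\bar\eta=O(\eps)$, and we have shown that
\begin{equation}\label{normal}
\gamma=\gamma'+O(\eps^{1+\tau}),\qquad \gamma'=\gamma_1'+2h+\gamma_2',\qquad h=c\,ab+O(\eps).
\end{equation}
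Here $\gamma'$ is $\T$-invariant, $\gamma_i'=\gamma_i+O(\eps)$ is a dual metric on $B_i$, and $h$ is divergence-free in both variables with respect to $\gamma_1,\gamma_2$.

\medskip\noindent\emph{Step 4: The second variation.}
Let $P_i$ and $\mu$ refer to $\gamma'$. Then $P_i=O(\eps)$, and the traces of the $P_i$ are $O(\eps^{1+\tau})$. In Case I the latter holds because $h=O(\eps^\tau)$, and in Case II because $K_i$ is a Killing field of both $\gamma_i$ and $\gamma_i'$. In Lemma \ref{second}(a) we have $\rho=O(\eps^\tau)$ in both cases. The inequality of Lemma \ref{second}(b) is algebraic, so it applies to the trace-free parts of the $P_i$. With Lemma \ref{base} we get
$$\int R_B(\gamma')\,d\mu\le-\frac18\int(P_1^2+P_2^2)\,d\mu+O(\eps^{2+\tau}).$$

Up to $O(\eps^{2+\tau})$, the difference $\hat R(\gamma,\eta)-R_B(\gamma')$ is the derivative of $\hat R(\cdot,\bar\eta)$ at $\gamma'$ in the direction $\gamma-\gamma'$. This derivative commutes with the circle action. In its integral we may therefore replace $\gamma-\gamma'$ by its circle average. Since $\gamma'-\gamma^*=O(\eps)$, Lemma \ref{first}(b) shows that the integral is $O(\eps^{2+\tau})$. By Lemma \ref{oneill},
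$$0\le\int R\,d\mu\le-\int\Big(\frac18(P_1^2+P_2^2)+\frac34f^2\omega^2\Big)d\mu+O(\eps^{2+\tau}).$$
Hence $P_1$, $P_2$ and $\omega$ are $O(\eps^{1+\tau/2})$.

\medskip\noindent\emph{Step 5: Normalization.}
Put $\vartheta=\eta-\bar\eta$. By (\ref{normal}), $\omega$ is the sum of a $V$-invariant function, the function $d\vartheta(X,Y)$ formed with $(\gamma^0,\eta^0)$, and an error $O(\eps^{1+\tau})$. The second summand has circle average zero, so it is $O(\eps^{1+\tau/2})$. By (B), $\vartheta=d^Hu+O(\eps^{1+\tau/2})$ with $u=O(\eps)$. Pull back by the map which rotates each point of $M$ through the angle $-u$. This preserves (\ref{normal}) and achieves $\eta-\bar\eta=O(\eps^{1+\tau/2})$.

As $B_i$ has no holomorphic quadratic differentials, $\bar\partial$ is surjective on its vector fields. So a diffeomorphism of $B_i$ of size $O(\eps)$ puts $\gamma_i'$ into the standard conformal class, up to $O(\eps^2)$. Pull back by an equivariant lift of the product of these two diffeomorphisms. This preserves the bounds for $P_i$ and $\eta-\bar\eta$.

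Lemma \ref{korn}, applied in each variable, now gives $h=c'ab+O(\eps^{1+\tau/2})$ for a constant $c'$. The bound for $P_i$ then gives $c'L_{K_i}\gamma_i'=O(\eps^{1+\tau/2})$. Finally, a gauge transformation of size $O(\eps)$ achieves $d^*(\bar\eta-\eta_\st)=0$.

The composition $\phi$ of all these diffeomorphisms has size $O(\eps)$, and $\D(\phi^*g)=O(\eps^{1+\tau/2})$. Since $m_0\sigma<\tau/10$, the proposition follows.
\end{proof}

\subsection{Openness}

\begin{proposition}\label{open}
Every nonnegatively curved metric $g$ sufficiently close to $g_0$ is isometric to a split metric.
\end{proposition}

\begin{proof}
Choose smoothing operators $S_N$ on vector fields such that, for $i\le j$,
$$\|S_N\xi\|_j\le C_jN^{j-i}\|\xi\|_i,\qquad \|\xi-S_N\xi\|_i\le C_jN^{i-j}\|\xi\|_j .$$
Put $\eps_{n+1}=\eps_n^{1+\kappa/4}$ and $N_{n+1}=N_n\eps_n^{-1/J_n}$, where $N_0=1$ and the integers $J_n\ge4/(\kappa\nu)$ will be chosen below. Then $N_n\le\eps_n^{-\nu}$.

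Starting with $\xi_0=0$, we construct vector fields $\xi_n$ which are small in $C^6$ and satisfy
$$\|\xi_n\|_j\le C_jN_n^{j-6}\quad(j\ge6),\qquad \|\D(g_n)\|_0\le\eps_n,\qquad\text{where } g_n=(\exp\xi_n)^*g.$$
Here $C_j$ are the constants of the smoothing operators. Proposition \ref{step} then applies to $g_n$, with constants $A_j$ which do not depend on $n$ and are controlled by $\|g\|_j$. Let $\phi_n$ be the resulting diffeomorphism. Write $\exp\xi_n\circ\phi_n=\exp\xi_n'$ and put $\xi_{n+1}=S_{N_{n+1}}\xi_n'$. Then
\begin{align*}
\|\xi_n'-\xi_n\|_j&\le C_j'N_n^{j+1}\eps_n^{1/2},\\
\|\xi_{n+1}-\xi_n'\|_j&\le C_{j+3J_n}N_{n+1}^{-3J_n}\|\xi_n'\|_{j+3J_n}\le C(j,J_n)N_n^{j+1}\eps_n^3 .
\end{align*}

Fix $J_0$, and choose $\eps_0$ so small that $C(j,J_0)\eps_0\le1$ for $j\le J_0$. Let $J_n$ increase to infinity so slowly that $C(j,J_n)\eps_n\le1$ for $j\le J_n$. For small $\eps_0$, the two estimates then keep $\xi_n'$ and $\xi_{n+1}$ small in $C^6$. This gives the required bounds for $\|\xi_{n+1}\|_j$. They also give
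$$\|\D(g_{n+1})\|_0\le\eps_n^{1+\kappa/3}+CN_n^3\eps_n^2\le\eps_{n+1}.$$
The choice of $\eps_0$ involves only finitely many derivatives of $g$. So the induction starts for all $g$ in a neighbourhood of $g_0$.

Since $J_n\to\infty$, we have $\log N_n=o(\log\eps_n^{-1})$. Hence $\xi_n$ converges in every $C^j$. The limit $\xi$ satisfies $\D((\exp\xi)^*g)=0$.
\end{proof}

\subsection{Compactness}

The field $V$ need not be a Killing field of a split metric, so bounds for it require an argument.

\begin{proposition}\label{compact}
Consider a sequence of nonnegatively curved split metrics on manifolds $M_{k,l}$. Suppose that the diameter, the inverse of the injectivity radius, and the curvature tensor with each of its covariant derivatives are uniformly bounded. Then $k$ and $l$ are bounded. After pulling back by diffeomorphisms, a subsequence converges smoothly to a split metric.
\end{proposition}

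\begin{proof}
The constants below depend only on the assumed bounds. The maps $M\to B$ and $\pi_i:M\to(B_i,\gamma_i)$ are Riemannian submersions, so $B$ and $B_i$ have nonnegative curvature. We use O'Neill's formulas ([Bes, 9.28]). In particular, for orthonormal horizontal vectors $X,Y$,
\begin{equation}\label{ON}
\sec_B(X,Y)=\sec_M(X,Y)+\tfrac34f^2d\eta(X,Y)^2 .
\end{equation}
Let $\ell=\int_0^{2\pi}f\,d\theta$ be the length of the parametrized orbits. It is a function on $B$.

\medskip\noindent\emph{Step 1: Orbits are not short.}
Let $y_0$ be a cone point of $B_2$. The slice $B_1\times\{y_0\}$ is totally geodesic in $B$ and isometric to $B_1$. By (\ref{ON}), the restriction of $d\eta$ to the slice is bounded by $C\sec_{B_1}^{1/2}/\ell$. So (\ref{flux}), Cauchy--Schwarz and Gauss--Bonnet give
\begin{equation}\label{kbound}
k\min_{B_1\times\{y_0\}}\ell\ \le\ C(\vol B_1)^{1/2}\ \le\ C\diam B_1 .
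\end{equation}
Hence the closed $3$-manifold $\Sigma=\pi_2^{-1}(y_0)$ has diameter at most $C\diam B_1$.

On the complement of any point of $B_i$ we can write $\Omega_i=d\vartheta_i$. Suppose that $\diam B_1$ is very small. Then $\Sigma$ lies in a contractible ball $U$ of radius $C\diam B_1$. If $\pi_2(U)\ne B_2$, the form $(\eta_\st-\vartheta_2)\wedge\pi_1^*\vol$ is closed on $U$ and has nonzero integral over $\Sigma$, which is impossible. So $\diam B_2\le C\diam B_1$. But then $\diam M\le C\diam B_1$, a contradiction. Thus $\diam B_1\ge C^{-1}$, and likewise for $B_2$.

A very short orbit would now lie in a contractible ball which surjects onto neither factor. The form $\eta_\st-\vartheta_1-\vartheta_2$ would be closed on this ball and have integral $2\pi$ over the orbit. So $\ell\ge C^{-1}$. By (\ref{kbound}) and its analogue for $B_2$, the numbers $k,l$ are bounded and $\vol B_i\ge C^{-1}$. Also $\vol B\ge\vol B_1\cdot\vol B_2\ge C^{-1}$.

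\medskip\noindent\emph{Step 2: First derivatives.}
The circle action maps horizontal geodesics to horizontal geodesics. So $V$ is a Jacobi field along each of them. If $X$ is the unit tangent, then
$$\nabla_XV=(Xf/f)V+\tfrac12f^2(i_Xd\eta)^\sharp .$$
The derivative of a Jacobi field is bounded in terms of its values at the times $0$ and $t_0$, for a small fixed $t_0$. Integrating over an orbit gives $\int|\nabla_XV|\,d\theta\le C\max\ell$. So $\ell\ge\frac12\max\ell$ on a ball of definite radius in $B$. By volume comparison this ball has definite volume. Since $\vol M=\int_B\ell$, we obtain $\ell\le C$.

It follows that $|d\eta|\int f^2d\theta\le C$, so $|d\eta|\le C$. Each orbit has a point with $f=\ell/2\pi$. There (\ref{ON}) gives $\sec_B\le C$, and then (\ref{ON}) gives $f|d\eta|\le C$ everywhere. Along a horizontal geodesic
$$f''=\big(\tfrac14f^2|i_Xd\eta|^2-\sec(X,V)\big)f\le Cf.$$
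As $f>0$ for all times, the Riccati inequality for $f'/f$ gives $|Xf|\le Cf$. O'Neill's formula for the curvature with three horizontal arguments now bounds $f|\nabla d\eta|$. Evaluating where $f=\ell/2\pi$, we get $|\nabla d\eta|\le C$ on $B$.

By (\ref{flux}) there is therefore a ball of definite radius in $B$ on which $|d\eta|\ge C^{-1}$. Let $W\subset M$ be its preimage. The holonomy angles of small loops at its centre fill an interval of definite length. So any two points of $M$ are joined by a horizontal path of bounded length. Hence $C^{-1}\le f\le C$.

\medskip\noindent\emph{Step 3: Higher derivatives.}
Let $s=(V,\nabla V|_{V^\perp})$, which is now bounded. We have $L_Vg=\psi\,\eta^2$ with $\psi=V(f^2)$, so $\nabla V$ is determined by $s$ and $\psi$. With $S=L_Vg$, every vector field satisfies
$$\langle\nabla^2_{Y,X}V,Z\rangle=\langle R(Y,V)X,Z\rangle+\tfrac12\big(\nabla_YS(X,Z)+\nabla_XS(Y,Z)-\nabla_ZS(X,Y)\big).$$
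For horizontal $X$, the only term containing $d\psi$ is $\frac12(X\psi)\eta(Y)\eta(Z)$. So the horizontal derivatives of $s$ are smooth functions of $(s,\psi)$. Its vertical derivative is a smooth function of $s$, $\psi$ and the horizontal derivatives of $\psi$.

Differentiating (\ref{ON}) along $V$ gives, for horizontal $X,Y$,
$$(L_VR)(X,Y,Y,X)=-\tfrac34\psi\,d\eta(X,Y)^2,$$
where $R$ is the curvature $4$-tensor. The left side and $d\eta$ are determined by $s$, $R$ and $\nabla R$. So on $W$ the function $\psi$ is a smooth function of $s$. Hence $\nabla s=\Psi(s)$ on $W$, where $\Psi$ is smooth with uniform bounds. All derivatives of $V$ are therefore bounded on $W$.

Let $q\in M$ be arbitrary, and let $\theta_*$ denote the differential of the rotation by $\theta$. The horizontal vectors $X$ at $q$ of bounded length with $\exp X\in W$ contain a ball of definite radius. For such $X$, the curve $\theta\mapsto\theta_*X$ is the image under the geodesic flow of a curve of the same kind over $W$. So all its derivatives are bounded. By linearity this holds for all bounded horizontal $X$. Thus $(\theta,X)\mapsto\exp(\theta_*X)$ is a chart near $q$ with uniform bounds, and in this chart $V=\partial_\theta$. So all derivatives of $V$ are bounded on $M$.

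\medskip\noindent\emph{Step 4: Convergence.}
We may assume that $(k,l)$ is constant. By Step 3, the function $f$, the form $d\eta$, and the curvatures of $B$ and of the slices $B_i$ have bounded covariant derivatives. We apply Cheeger--Gromov compactness for orbifolds ([KL, Section 4]) and uniformization to the $B_i$. After automorphisms $z\mapsto\lambda z$ of the factors, the $\gamma_i$ subconverge smoothly. These automorphisms preserve $K_i$ and lift equivariantly to $M$.

Positivity of $\gamma$ means that $r=|c|\,|K_1|_{B_1}|K_2|_{B_2}<1$, so $c$ is bounded. If $c\ne0$, then $K_1$ is a Killing field of $B$. It vanishes with fixed rotation rate at a pair of cone points, so the curvature and diameter bounds give $|K_1|_B\le C$. Since $|K_1|_B^2=|K_1|^2_{B_1}/(1-r^2)$, the maximum of $r$ stays away from $1$. Hence $\gamma$ subconverges to a positive definite split tensor.

After gauge transformations we have $d^*(\eta-\eta_\st)=0$. Since $H^1(B;\R)=0$, the bounds for $d\eta$ give bounds for $\eta$ in every $C^j$. So $\eta$, and then $f$, subconverge as well.
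\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{rigid}]
Consider the nonnegatively curved metrics on $M_{k,l}$ which are isometric to a split metric. This set is invariant and contains the standard metric. It is open by Proposition \ref{open}.

Suppose that a sequence in this set converges to $g$. By Proposition \ref{compact}, isometric copies of a subsequence converge to a split metric. The isometries subconverge too, so $g$ belongs to the set. The last assertion of the theorem is the bound for $k$ and $l$ in Proposition \ref{compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $l=16$ for $S^2\times S^3$ and $l=13$ for the nontrivial bundle, and let $k$ run through the primes greater than $13$. By Proposition \ref{top} and Theorem \ref{rigid}, each $k$ gives a nonempty open and closed subset $\mathcal C_k$ of $\Mod(M)$. Each point, and hence each connected component, lies in only finitely many $\mathcal C_k$. So the union of the $\mathcal C_k$ contains infinitely many components.

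A split metric has $R_B=0$. If it is nonnegatively curved, Lemma \ref{oneill} gives $\omega=0$. By Lemma \ref{first}(a), the joint orbits of $\X$ and $\Y$ with $\alpha,\beta\ne0$ then project to totally geodesic immersed flat planes through every point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By [BKS, Proposition 2.8] (see also [TW, Section 3]), the map $g\mapsto g+dt^2$ identifies $\Mod(M)$ with an open and closed subset of $\Mod(M\times\R)$. Now apply Theorem \ref{main}.
\end{proof}

\subsubsection*{References}

{\small
\begin{description}
\item{[Ba]} D. Barden, \emph{Simply connected five-manifolds}, Ann. of Math. {\bf 82} (1965), 365--385.
\item{[BDS]} J.-P. Bourguignon, A. Deschamps, P. Sentenac, \emph{Conjecture de H. Hopf sur les produits de vari\'et\'es}, Ann. Sci. \'Ecole Norm. Sup. {\bf 5} (1972), 277--302.
\item{[Be]} M. Berger, \emph{Trois remarques sur les vari\'et\'es riemanniennes \`a courbure positive}, C. R. Acad. Sci. Paris {\bf 263} (1966), A76--A78.
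\item{[Bes]} A. L. Besse, \emph{Einstein manifolds}, Springer 1987.
\item{[BKS]} I. Belegradek, S. Kwasik, R. Schultz, \emph{Moduli spaces of non-negative sectional curvature and non-unique souls}, J. Diff. Geom. {\bf 89} (2011), 49--86.
\item{[Ch]} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Diff. Geom. {\bf 8} (1973), 623--628.
\item{[De1]} A. Dessai, \emph{On the moduli space of nonnegatively curved metrics on Milnor spheres}, arXiv:1712.08821.
\item{[De2]} A. Dessai, \emph{Moduli space of nonnegatively curved metrics on manifolds of dimension $4k+1$}, Algebr. Geom. Topol. {\bf 22} (2022).
\item{[DG]} A. Dessai, D. Gonz\'alez-\'Alvaro, \emph{Moduli space of metrics of nonnegative sectional or positive Ricci curvature on homotopy real projective spaces}, Trans. Amer. Math. Soc. {\bf 374} (2021), 1--33.
\item{[DKT]} A. Dessai, S. Klaus, W. Tuschmann, \emph{Nonconnected moduli spaces of nonnegative sectional curvature metrics on simply connected manifolds}, Bull. London Math. Soc. {\bf 50} (2018), 96--107.
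\item{[GFL]} S. Guo, E. X. Fang, J. Lu, \emph{A metric with positive sectional curvature on $S^2\times S^3$}, arXiv:2608.22133.
\item{[Go]} M. J. Goodman, \emph{On the moduli spaces of metrics with nonnegative sectional curvature}, Ann. Global Anal. Geom. {\bf 57} (2020), 305--320.
\item{[GW]} M. J. Goodman, J. Wermelinger, \emph{The moduli space of nonnegatively curved metrics on quotients of $S^2\times S^3$ by involutions}, arXiv:2204.01189.
\item{[KL]} B. Kleiner, J. Lott, \emph{Geometrization of three-dimensional orbifolds via Ricci flow}, Ast\'erisque {\bf 365} (2014), 101--177.
\item{[KPT]} V. Kapovitch, A. Petrunin, W. Tuschmann, \emph{Non-negative pinching, moduli spaces and bundles with infinitely many souls}, J. Diff. Geom. {\bf 71} (2005), 365--383.
\item{[KS]} M. Kreck, S. Stolz, \emph{Nonconnected moduli spaces of positive sectional curvature metrics}, J. Amer. Math. Soc. {\bf 6} (1993), 825--850.
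\item{[MMM]} M. Micheli, P. W. Michor, D. Mumford, \emph{Sobolev metrics on diffeomorphism groups and the derived geometry of spaces of submanifolds}, Izv. Math. {\bf 77} (2013), 541--570.
\item{[Mo]} J. Moser, \emph{A new technique for the construction of solutions of nonlinear differential equations}, Proc. Nat. Acad. Sci. USA {\bf 47} (1961), 1824--1831.
\item{[Ot]} S. S. Ottenburger, \emph{Geometric deformations and topology in positive sectional curvature}, arXiv:2612.13073.
\item{[SS]} R. Spatzier, M. Strake, \emph{Some examples of higher rank manifolds of nonnegative curvature}, Comment. Math. Helv. {\bf 65} (1990), 299--317.
\item{[TW]} W. Tuschmann, M. Wiemeler, \emph{On the topology of moduli spaces of non-negatively curved Riemannian metrics}, arXiv:1712.07052.
\item{[Ya]} K. Yano, \emph{On harmonic and Killing vector fields}, Ann. of Math. {\bf 55} (1952), 38--45.
\end{description}
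}

\end{document}
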